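\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\conv}{conv}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\newtheorem{rk}[thm]{Remark}
\newtheorem{qn}[thm]{Question}

\begin{document}

\title[Quadratic Gr\"obner bases for dilations and Minkowski sums]
{Quadratic Gr\"obner bases for dilations and Minkowski sums of lattice polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper has two main results.

\noindent $\triangleright$ If $P$ is a lattice polytope of dimension $d$, then the toric ideal of $cP$ has a quadratic Gr\"obner basis for every $c\ge d$, and in fact as soon as $c$ reaches the degree of the $h^*$-polynomial. No change of coordinates is made, and the field is arbitrary. The same holds for $c_1P_1+\dots+c_mP_m$ whenever $c_i\ge\dim P_i$, hence for every lattice zonotope.

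\noindent $\triangleright$ The toric ideal of every transversal polymatroid has an initial ideal generated by squarefree quadrics. Thus every Minkowski sum of coordinate simplices has a regular unimodular flag triangulation.

Both come from a single term order, which resembles the content-lex orders of Hersh and Welker. It follows that the associated monoid posets are homotopically Cohen--Macaulay and that the residue fields have minimal cellular resolutions.
\end{abstract}

\maketitle

\section{Introduction.}

Let $P\subset\R^N$ be a lattice polytope of dimension $d$, and let $\Lambda_P$ be the monoid of pairs $(n,p)$ with $n\in\N$ and $p\in nP\cap\Z^N$. For a field $k$, the semigroup ring $k[\Lambda_P]$ is the section ring of the polarized toric variety of $P$. Take one variable $z_a$ for each lattice point $a$ of $P$, and let $I_P$ be the kernel of the map sending $z_a$ to the monomial of $(1,a)$. We say that \emph{$P$ has a quadratic Gr\"obner basis} if this map is onto and $I_P$ has a Gr\"obner basis of quadrics in the variables $z_a$. This property does not depend on $k$. It implies that $k[\Lambda_P]$ is Koszul, but the converse fails \cite{OH}.

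Bruns, Gubeladze and Trung \cite{BGT} proved that $k[\Lambda_{cP}]$ is Koszul for all $c\ge d$. Hering \cite{He} lowered the threshold to the degree $s\le d$ of the polynomial $h^*_P$ defined by
\[
\sum_{n\ge0}|nP\cap\Z^N|\,t^n=\frac{h_P^*(t)}{(1-t)^{d+1}}.
\]
Much less has been known about Gr\"obner bases. Some dilation of $P$ has a quadratic one, by the triangulation theorem of Knudsen, Mumford and Waterman (see \cite{BGT,HPPS}), but the factor depends on $P$. Eisenbud, Reeves and Totaro \cite{ERT} obtain quadratic Gr\"obner bases for Veronese subrings of order at least half the regularity, but only after a generic change of coordinates, which destroys the toric structure. Shibuta \cite{Sh} keeps the coordinates, at the cost of a threshold that grows with the number of variables. We know of no earlier threshold, in general dimension, that depends on $d$ alone. Our first result shows that the Koszul threshold already suffices.

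\begin{thm}\label{main-dilate}
Let $P,P_1,\dots,P_m\subset\R^N$ be lattice polytopes, and let $c,c_1,\dots,c_m$ be positive integers.
\begin{itemize}
\item[(i)] If $c\ge\deg h^*_P$, in particular if $c\ge\dim P$, then $cP$ has a quadratic Gr\"obner basis.
\item[(ii)] If $c_i\ge\dim P_i$ for all $i$, then $c_1P_1+\dots+c_mP_m$ has a quadratic Gr\"obner basis. In particular, every lattice zonotope has one.
\end{itemize}
\end{thm}

Generation in degree one in (ii) is due to Higashitani \cite{Hi}.

Our second result concerns the Gr\"obner form of White's conjecture, which asks whether the base ring of a discrete polymatroid is defined by a Gr\"obner basis of quadrics \cite{HH}. In 2026 the answer was shown to be negative for the Fano matroid \cite{BCLLM,DFMR}, so the problem is now to find the classes for which it is positive. The known ones rest largely on sorting; see \cite[Chapter 14]{St} and, for dilations, \cite{Er}.

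For a nonempty subset $S$ of a finite set $E$, put $\Delta_S=\conv\{e_f\mid f\in S\}$. The \emph{transversal polymatroid} of $S_1,\dots,S_m$ has as its bases the vectors $e_{f_1}+\dots+e_{f_m}$ with $f_i\in S_i$. Conca \cite{Co} proved that its base ring is Koszul. To our knowledge the Gr\"obner question for this class has remained open since then.

\begin{thm}\label{main-transversal}
The toric ideal of every transversal polymatroid has an initial ideal generated by squarefree quadratic monomials. The polytope $\Delta_{S_1}+\dots+\Delta_{S_m}$ has a regular unimodular flag triangulation.
\end{thm}

The method resembles a construction of Hersh and Welker \cite{HW}. They order the saturated chains of a monoid poset in two stages, first by content and then lexicographically within a content class. A leading term whose letters are spread along a chain yields a critical cell of low dimension, and they cancel such cells by shifting letters without changing the content.

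We work with factorizations in place of chains. The content of a factorization is the list of vertices of a fixed triangulation from which its factors are built. A bad content may be spread over many factors, so that no two of them reveal it. We choose the lexicographic stage so that exchanges between two factors, which preserve content, shift every essential vertex into the first factor. That factor then determines a cell of the triangulation, and each other factor can be tested against it separately.

Ordering the variables of a Veronese ring so that a few factors reveal a leading term is also the idea of \cite{ERT,Sh}. What is new here is the use of a half-open decomposition, in the sense of \cite{Sta,KV}, to decide which vertices are essential.

Section \ref{background} collects background. Section \ref{order} constructs the term order and proves a general criterion. Theorems \ref{main-dilate} and \ref{main-transversal} are deduced from it in Sections \ref{dilations} and \ref{transversal}. Section \ref{applications} gives applications to monoid posets, resolutions and toric varieties, and Section \ref{questions} contains remarks and open questions.

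\section{Background}\label{background}

\subsection{Fibres and Standard Monomials}

Let $\Lambda$ be a graded affine monoid generated by its set $\A$ of elements of degree one, and let $I\subset k[z_a\mid a\in\A]$ be its toric ideal. The \emph{fibre} of $\lambda\in\Lambda$ is the set of monomials $z_{a_1}\cdots z_{a_n}$ with $a_1+\dots+a_n=\lambda$. Fix a term order. A monomial is \emph{standard}, that is, outside the initial ideal of $I$, exactly when it is the least member of its fibre \cite[Chapters 4 and 5]{St}. Call a monomial \emph{locally standard} if all its divisors of degree two are standard.

\begin{lem}\label{local}
Suppose that for each $\lambda\ne0$ there is $\alpha(\lambda)\in\A$ such that $z_{\alpha(\lambda)}$ divides every locally standard monomial in the fibre of $\lambda$. Then the initial ideal of $I$ is generated in degree two.
\end{lem}

\begin{proof}
Divisors of locally standard monomials are locally standard. Dividing by $z_{\alpha(\lambda)}$ and using induction on the degree, we see that each fibre contains at most one locally standard monomial. The standard monomial of the fibre is one. Hence every non-standard monomial has a non-standard divisor of degree two.
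\end{proof}

\subsection{Cayley Cones and Regular Triangulations}

The material of this subsection and the next is standard; see \cite{HRS,KV}. We include the short proofs.

Let $P_1,\dots,P_m\subset\R^N$ be lattice polytopes. For each $i$ let $V_i$ be a set of vectors $(e_i,p)\in\Z^m\times\Z^N$ with $p\in P_i$, including those for which $p$ is a vertex of $P_i$. We call the members of $V_i$ the \emph{vertices of colour $i$}. Put $V=\bigcup_iV_i$ and $C=\cone V$, and let $W$ be the linear span of $V$. Write $\deg=(\deg_1,\dots,\deg_m)$ for the first $m$ coordinates. The lattice points of $C$ of degree $(n_1,\dots,n_m)$ correspond to the lattice points of $n_1P_1+\dots+n_mP_m$.

Choose positive reals $\omega_v$, $v\in V$, which are linearly independent over $\Q$, and put
\[
D=\{y\in W^*\mid y(v)\le\omega_v\text{ for all }v\in V\}.
\]
This polyhedron is nonempty and contains no line. For $y\in D$ the set $\{v\mid y(v)=\omega_v\}$ is linearly independent, since a rational dependence among its members would give one among the $\omega_v$. If $y$ is an extreme point of $D$, this set is therefore a basis $\sigma$ of $W$. We call such a basis a \emph{cell} and write $y=y_\sigma$.

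A \emph{representation} of $\lambda\in C$ is a vector $\theta\in\R_{\ge0}^V$ with $\sum_v\theta_vv=\lambda$. Its \emph{weight} is $\sum_v\theta_v\omega_v$. Let $w(\lambda)$ be the least weight of a representation of $\lambda$.

\begin{lem}\label{lp}
Each $\lambda\in C$ has a unique representation $\theta(\lambda)$ of weight $w(\lambda)$. A representation equals $\theta(\lambda)$ if and only if its support lies in a cell. Moreover $w(\lambda)=\max_\sigma y_\sigma(\lambda)$, and
\[
y_\sigma(\lambda)=w(\lambda)\iff\supp\theta(\lambda)\subseteq\sigma\iff\lambda\in\cone\sigma .
\]
\end{lem}

\begin{proof}
For any representation $\theta$ and any cell $\sigma$,
\[
\sum_v\theta_v\omega_v-y_\sigma(\lambda)=\sum_v\theta_v\bigl(\omega_v-y_\sigma(v)\bigr)\ge0,
\]
with equality if and only if $\supp\theta\subseteq\sigma$. By linear programming duality, $w(\lambda)=y_\sigma(\lambda)$ for some cell $\sigma$. Every representation of least weight is then supported in this basis, so there is only one. The other assertions follow from the displayed inequality.
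\end{proof}

\subsection{Half-Open Cones and Box Points}

Fix a point $u$ in the relative interior of $C$ which is \emph{generic} in the following sense: its coordinates in each cell are nonzero, and the numbers
\[
h(\sigma)=y_\sigma(u)
\]
are distinct. Generic points are dense in $C$. Let $R(\sigma)$ be the set of $v\in\sigma$ at which the coordinate of $u$ in the basis $\sigma$ is negative. For $\lambda\in C$, let $\sigma(\lambda)$ be the cell with the largest value of $h$ among those whose cones contain $\lambda$.

\begin{lem}\label{halfopen}
Let $\lambda,\mu\in C$.
\begin{itemize}
\item[(i)] We have $\sigma(\lambda)=\sigma$ if and only if $R(\sigma)\subseteq\supp\theta(\lambda)\subseteq\sigma$.
\item[(ii)] If $\theta(\lambda+\mu)=\theta(\lambda)+\theta(\mu)$, then $h(\sigma(\lambda+\mu))\le h(\sigma(\lambda))$, with equality only if $\sigma(\lambda+\mu)=\sigma(\lambda)$.
\end{itemize}
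\end{lem}

\begin{proof}
For small $\varepsilon>0$, the only cell maximizing $y_\sigma(\lambda+\varepsilon u)=y_\sigma(\lambda)+\varepsilon h(\sigma)$ is $\sigma(\lambda)$. By Lemma \ref{lp}, we therefore have $\sigma=\sigma(\lambda)$ exactly when $\lambda+\varepsilon u\in\cone\sigma$ for all small $\varepsilon>0$. This holds if and only if the coordinates of $\lambda$ in $\sigma$ are nonnegative, and positive on $R(\sigma)$. This proves (i). In (ii), every cell containing $\supp\theta(\lambda+\mu)$ contains $\supp\theta(\lambda)$.
\end{proof}

A \emph{box point} of the cell $\sigma$ is a lattice point $\sum_{v\in\sigma}\beta_vv$ with
\[
0<\beta_v\le1\ \text{ for }v\in R(\sigma),\qquad 0\le\beta_v<1\ \text{ for }v\in\sigma\setminus R(\sigma).
\]
Let $\lambda\in C$ be a lattice point and $\sigma=\sigma(\lambda)$. Reducing $\theta(\lambda)$ modulo $1$ into these ranges gives a vector $\beta(\lambda)$ supported in $\sigma$, and by Lemma \ref{halfopen}(i),
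\begin{equation}\label{split}
\theta(\lambda)=\beta(\lambda)+F(\lambda),\qquad F(\lambda)\in\N^\sigma .
\end{equation}
Hence $b(\lambda)=\sum_v\beta_v(\lambda)v$ is a box point of $\sigma$. We regard $F(\lambda)$ as a multiset of vertices. By the same lemma, $\lambda\mapsto(\sigma(\lambda),b(\lambda),F(\lambda))$ is a bijection from the lattice points of $C$ onto the triples consisting of a cell $\sigma$, a box point of $\sigma$, and an element of $\N^\sigma$.

\section{Content-lex term orders and anchors}\label{order}

Fix a nonzero vector $\mathbf c=(c_1,\dots,c_m)\in\N^m$, and put $P=c_1P_1+\dots+c_mP_m$. We identify $\Lambda_P$ with the monoid $\Lambda$ of lattice points of $C$ whose degree lies in $\N\mathbf c$. Let $\A$ be the set of those of degree $\mathbf c$, which we call \emph{generators}. Throughout this section we assume:
\begin{equation}\label{small}
\deg_i b\le c_i\quad\text{for every box point $b$ and every colour $i$.}
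\end{equation}

\subsection{The term order}

Number the vertices by a bijection $\pi:V\to\{1,\dots,|V|\}$.

\begin{defn}
A point $\lambda\in\Lambda$ is \emph{integral} if $\theta(\lambda)\in\N^V$, and \emph{fractional} otherwise. The \emph{content} of a monomial $z_{a_1}\cdots z_{a_n}$ is $\sum_j\theta(a_j)$, and its \emph{weight} is $\sum_jw(a_j)$.
\end{defn}

The content of a monomial in the fibre of $\lambda$ is a representation of $\lambda$ with the same weight as the monomial. So the monomial has weight at least $w(\lambda)$, with equality exactly when its content is $\theta(\lambda)$.

\begin{defn}\label{def-order}
Order $\A$ linearly by applying the following rules in turn, and breaking any remaining ties arbitrarily:
\begin{enumerate}
\item fractional generators come before integral ones;
\item a smaller value of $h(\sigma(a))$ comes first;
\item a smaller value of $\rho(a)=\sum_v\theta_v(a)\pi(v)$ comes first.
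\end{enumerate}
Order monomials first by degree, then by weight, and then by the number of fractional factors, with smaller values first. If all three agree, list the factors of each monomial in increasing order, and let the lexicographically earlier list give the smaller monomial. Call this order $\prec$.
\end{defn}

The first three comparisons are additive, and the last is the reverse lexicographic order. Thus $\prec$ is a term order.

\subsection{Anchors}

Let $\lambda\in\Lambda$ have degree $n\mathbf c$ with $n\ge1$. The multiset $F(\lambda)$ has $nc_i-\deg_ib(\lambda)$ members of colour $i$. By \eqref{small} we may select, in each colour $i$, the first $c_i-\deg_ib(\lambda)$ of them in the order given by $\pi$, counted with multiplicity. Let $G(\lambda)$ be the multiset of selected vertices.

\begin{defn}
The \emph{anchor} of $\lambda$ is the generator
\[
\alpha(\lambda)=b(\lambda)+\sum_vG_v(\lambda)\,v .
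\]
\end{defn}

\begin{lem}\label{anchor}
Let $\lambda\in\Lambda$ have degree $n\mathbf c$ with $n\ge1$.
\begin{itemize}
\item[(i)] We have $\theta(\alpha(\lambda))=\beta(\lambda)+G(\lambda)$ and $\sigma(\alpha(\lambda))=\sigma(\lambda)$. The anchor is integral if and only if $\lambda$ is.
\item[(ii)] The fibre of $\lambda$ contains a monomial $z_{\alpha(\lambda)}z_{a_2}\cdots z_{a_n}$ of content $\theta(\lambda)$ in which $a_2,\dots,a_n$ are integral. In particular $\A$ generates $\Lambda$.
\item[(iii)] The standard monomial in the fibre of $\lambda$ has content $\theta(\lambda)$ and at most one fractional factor.
\end{itemize}
\end{lem}

\begin{proof}
The vector $\beta(\lambda)+G(\lambda)$ is supported in $\sigma(\lambda)$, is positive on $R(\sigma(\lambda))$, and is congruent to $\theta(\lambda)$ modulo $1$. So (i) follows from Lemmas \ref{lp} and \ref{halfopen}(i).

The multiset $F(\lambda)-G(\lambda)$ has $(n-1)c_i$ members of colour $i$. Divide it into $n-1$ multisets, each with $c_i$ members of colour $i$ for every $i$, and let $a_2,\dots,a_n$ be their sums. Each of these multisets is supported in the cell $\sigma(\lambda)$, so it is the vector $\theta(a_j)$ of its sum. This proves (ii).

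The monomial in (ii) has the least possible weight and at most one fractional factor. By Definition \ref{def-order}, the same is true of the least monomial in the fibre. This proves (iii).
\end{proof}

The next lemma is the main step. In a standard product of two generators, the first has already absorbed everything essential from the second.

\begin{lem}\label{pair}
Let $a\le a'$ be generators such that $z_az_{a'}$ is standard. Then:
\begin{itemize}
\item[(i)] $a'$ is integral;
\item[(ii)] $\supp\theta(a')\subseteq\sigma(a)$;
\item[(iii)] if $v\in\supp F(a)$ and $v'\in\supp\theta(a')$ have the same colour, then $\pi(v)\le\pi(v')$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\mu=a+a'$. By Lemma \ref{anchor}(iii), we have $\theta(\mu)=\theta(a)+\theta(a')$, and at most one of $a,a'$ is fractional. Fractional generators come first, so (i) holds. It follows that $a$, $\mu$ and $\alpha(\mu)$ are all integral or all fractional.

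Compare $z_az_{a'}$ with the monomial $z_{\alpha(\mu)}z_{\mu-\alpha(\mu)}$ of Lemma \ref{anchor}(ii). They lie in the same fibre, and they have the same weight and the same number of fractional factors. If $\alpha(\mu)<a$, the second monomial would be the smaller. Since $z_az_{a'}$ is standard,
\begin{equation}\label{notless}
a\le\alpha(\mu).
\end{equation}
Rule (1) of Definition \ref{def-order} does not separate $a$ from $\alpha(\mu)$. By \eqref{notless} and rule (2),
\[
h(\sigma(a))\le h(\sigma(\alpha(\mu)))=h(\sigma(\mu)).
\]
Lemma \ref{halfopen}(ii) now gives $\sigma(\mu)=\sigma(a)$. As $\supp\theta(a')\subseteq\supp\theta(\mu)$, this proves (ii).

The points $\mu$ and $a$ have the same cell, and $\theta(\mu)\equiv\theta(a)$ modulo $1$. Hence $\beta(\mu)=\beta(a)$ and $F(\mu)=F(a)+\theta(a')$. Both $F(a)$ and $G(\mu)$ are submultisets of $F(\mu)$ with $c_i-\deg_ib(\mu)$ members of colour $i$. Among all such submultisets, $G(\mu)$ is the only one on which the sum of the values of $\pi$ is least.

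Rules (1) and (2) do not separate $a$ from $\alpha(\mu)$, so \eqref{notless} and rule (3) give $\rho(a)\le\rho(\alpha(\mu))$. Therefore $F(a)=G(\mu)$. Thus in each colour $F(a)$ is an initial segment of $F(a)+\theta(a')$, which is (iii).
\end{proof}

\begin{thm}\label{criterion}
If \eqref{small} holds, then $P=c_1P_1+\dots+c_mP_m$ has a quadratic Gr\"obner basis with respect to $\prec$. If in addition $\mathbf c\in\{0,1\}^m$ and all generators are integral, then the initial ideal is squarefree.
\end{thm}

\begin{proof}
By Lemma \ref{anchor}(ii), $\Lambda$ is generated by $\A$. Let $z_{a_1}\cdots z_{a_n}$ be a locally standard monomial in the fibre of $\lambda\ne0$, with $a_1\le\dots\le a_n$. By Lemma \ref{local}, it suffices to show that $a_1=\alpha(\lambda)$.

Put $\sigma=\sigma(a_1)$, and apply Lemma \ref{pair} to $a_1$ and $a_j$ for each $j\ge2$. By part (ii), the content $\sum_j\theta(a_j)$ is supported in $\sigma$, so it equals $\theta(\lambda)$. It is positive on $R(\sigma)$ because $\theta(a_1)$ is. Hence $\sigma(\lambda)=\sigma$. By part (i),
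\[
\beta(\lambda)=\beta(a_1),\qquad F(\lambda)=F(a_1)+\sum_{j\ge2}\theta(a_j).
\]
By part (iii), $F(a_1)$ is an initial segment of $F(\lambda)$ in each colour $i$, and it has $c_i-\deg_ib(\lambda)$ members of that colour. So $F(a_1)=G(\lambda)$ and $a_1=\alpha(\lambda)$.

Under the additional hypotheses, $\theta(a)$ consists, for each generator $a$, of exactly one vertex of each colour $i$ with $c_i=1$. The only monomial of content $2\theta(a)=\theta(2a)$ is then $z_a^2$. By Lemma \ref{anchor}(iii), $z_a^2$ is standard. So the quadratic generators of the initial ideal are squarefree.
\end{proof}

\begin{examp}\label{triangle}
Let $P_1=\conv\{(1,0),(0,1),(-1,-1)\}$. Let $V=\{o,p,q,r\}$ consist of its lattice points, where $o$ is the interior one, so that $p+q+r=3o$. If $3\omega_o<\omega_p+\omega_q+\omega_r$, the cells are $\{o,p,q\}$, $\{o,p,r\}$ and $\{o,q,r\}$. Take a generic $u=u_1o+u_2p+u_3q$ with $u_1>0$ and $u_2>u_3>0$. The sets $R(\sigma)$ are then $\emptyset$, $\{r\}$ and $\{q,r\}$, and the box points are $0$, $r$ and $q+r$.

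Let $c=2$ and consider $z_{o+p}z_{o+q}z_{o+r}$. Its weight is not least in its fibre, although each of its quadratic divisors has least weight in its own fibre. The anchor of $(o+q)+(o+r)$ is $q+r$, so the lexicographic stage replaces $z_{o+q}z_{o+r}$ by $z_{q+r}z_{2o}$. After this shift the non-face $\{p,q,r\}$ lies in the two factors $z_{q+r}z_{o+p}$, which reduce to $z_{2o}^2$.
\end{examp}

\section{Dilations, Minkowski sums and zonotopes}\label{dilations}

It remains to bound the degrees of the box points. In this section $\omega$ and the generic point $u$ are arbitrary.

\begin{prop}\label{boxbound}
Every box point $b$ satisfies $\deg_ib\le\dim P_i$ for all $i$. If $m=1$, then $\deg b\le\deg h^*_{P_1}$.
\end{prop}

\begin{proof}
Let $b=\sum_v\beta_vv$ be a box point of $\sigma$. The coordinates of $u$ at the vertices in $\sigma\cap V_i$ add up to $\deg_iu$, which is positive because $u$ is in the relative interior of $C$. So some $v\in\sigma\cap V_i$ is not in $R(\sigma)$, and for this vertex $\beta_v<1$. The members of $\sigma\cap V_i$ come from affinely independent points of $P_i$. Hence
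\[
\deg_ib=\sum_{v\in\sigma\cap V_i}\beta_v<|\sigma\cap V_i|\le\dim P_i+1 .
\]
Since $\deg_ib$ is an integer, the first claim follows.

If $m=1$, each cell has $\dim P_1+1$ members, all of degree one. The bijection following \eqref{split} then gives Stanley's formula $h^*_{P_1}(t)=\sum_\sigma\sum_bt^{\deg b}$, where $b$ runs over the box points of $\sigma$. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-dilate}]
In both parts, Proposition \ref{boxbound} verifies \eqref{small}, so Theorem \ref{criterion} applies. A lattice zonotope is a Minkowski sum of lattice segments, and for these we may take every $c_i=1$.
\end{proof}

A squarefree quadratic initial ideal of $I_P$, for $\Lambda_P$ generated in degree one, is the Stanley--Reisner ideal of a regular unimodular flag triangulation of $P$ \cite[Chapter 8]{St}. This gives the following.

\begin{cor}\label{unimodular}
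Let $p_1,\dots,p_m\in\Z^N$ be nonzero vectors such that every linearly independent subfamily extends to a basis of $\Z^N$. Then the zonotope $\sum_i[0,p_i]$ has a regular unimodular flag triangulation.
\end{cor}

\begin{proof}
Take $V_i=\{(e_i,0),(e_i,p_i)\}$ and $\mathbf c=(1,\dots,1)$. Let $a$ be a generator, and let $J$ be the set of colours $i$ for which both members of $V_i$ lie in $\supp\theta(a)$. The vectors $p_i$, $i\in J$, are linearly independent. Let $t_i$ be the coefficient of $(e_i,p_i)$ in $\theta(a)$. For $i\notin J$ we have $t_i\in\{0,1\}$, so $\sum_{i\in J}t_ip_i$ is a lattice point. By hypothesis every $t_i$ is then an integer. Thus all generators are integral, and the last part of Theorem \ref{criterion} applies.
\end{proof}

\section{Transversal polymatroids}\label{transversal}

For simplices $\Delta_{S_i}$, Proposition \ref{boxbound} would require $c_i\ge|S_i|-1$. We do better by adding one colour and placing $u$ close to the face which that colour spans. The description of the cells by spanning trees is that of Postnikov \cite{Po}.

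Let $S_1,\dots,S_m$ be nonempty subsets of $E$, and put $S_0=E$. Use the colours $0,1,\dots,m$, with
\[
P_i=\Delta_{S_i},\qquad V_i=\{(e_i,e_f)\mid f\in S_i\},\qquad \mathbf c=(0,1,\dots,1).
\]
Then $P=\Delta_{S_1}+\dots+\Delta_{S_m}$. The members of $V$ are the incidence vectors of the edges of a connected bipartite graph on the node set $\{0,\dots,m\}\sqcup E$. A set of such vectors is linearly independent exactly when the edges form a forest. So every cell is a spanning tree, which we root at the node $0$.

\begin{prop}\label{trees}
For every lattice point $\lambda\in C$ we have $\theta(\lambda)\in\N^V$. If the generic point $u$ is close enough to $u_0=\sum_{f\in E}(e_0,e_f)$, then \eqref{small} holds.
\end{prop}

\begin{proof}
Let $v$ be an edge of a cell $\sigma$, and let $T$ be the node set of the component of $\sigma\setminus\{v\}$ that does not contain $0$. Consider the linear form
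\[
\ell(x)=\sum_{f\in T\cap E}x_f-\sum_{i\in T\setminus E}x_i .
\]
It vanishes on every other edge of $\sigma$, since such an edge has both ends or neither end in $T$. We have $\ell(v)=1$ if the end of $v$ that lies in $T$ belongs to $E$, and $\ell(v)=-1$ otherwise. The coordinate at $v$ of any $x\in W$, in the basis $\sigma$, is therefore $\ell(v)\ell(x)$. This is an integer when $x$ is a lattice point, which proves the first claim.

Suppose that $\ell(v)=1$. Since $0\notin T$, the coordinate of $u_0$ at $v$ is $|T\cap E|>0$. There are finitely many pairs $(\sigma,v)$, so all these coordinates stay positive for $u$ near $u_0$. Such a generic $u$ exists because $u_0\in C$.

For this $u$, every edge in $R(\sigma)$ has $\ell(v)=-1$, that is, it joins a node $i\in\{1,\dots,m\}$ to its parent in $\sigma$. So $R(\sigma)$ has at most one member of each colour $i\ge1$ and none of colour $0$. By the first claim, the only box point of $\sigma$ is $\sum_{v\in R(\sigma)}v$. Its degree is at most $(0,1,\dots,1)$.
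\end{proof}

\begin{proof}[Proof of Theorem \ref{main-transversal}]
By Proposition \ref{trees}, every generator is a sum of one vertex of each colour $1,\dots,m$. So the lattice points of $P$ are exactly the bases of the transversal polymatroid, and $I_P$ is its toric ideal. All the hypotheses of Theorem \ref{criterion} hold. Hence $I_P$ has a squarefree quadratic initial ideal, and the triangulation follows as before.
\end{proof}

\section{Applications: monoid posets, cellular resolutions and toric varieties}\label{applications}

Order an affine monoid $\Lambda$ by $\mu\le\lambda$ when $\lambda-\mu\in\Lambda$. For standard graded $\Lambda$, the Koszul property over $k$ is equivalent to the intervals of this poset being Cohen--Macaulay over $k$ \cite{PRS}. This is a statement about homology only. A quadratic Gr\"obner basis also controls the homotopy type.

\begin{thm}[Hersh and Welker {\cite[Sections 5 and 6]{HW}}]\label{hw}
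Suppose that the toric ideal of a standard graded affine monoid $\Lambda$ has a quadratic Gr\"obner basis. Then $\Lambda$ is homotopically Cohen--Macaulay. Moreover, its order complex has a discrete Morse function whose critical cells support a minimal free cellular resolution of $k$ over $k[\Lambda]$, and the label sequences of these cells form a regular language.
\end{thm}

Together with Theorems \ref{main-dilate} and \ref{main-transversal}, this gives:

\begin{cor}
Let $Q$ be any of the polytopes in the conclusions of Theorems \ref{main-dilate} and \ref{main-transversal}. For each $\lambda\in\Lambda_Q$ of degree $n\ge2$, the open interval $(0,\lambda)$ is homotopy equivalent to a wedge of $(n-2)$-spheres. The field $k$ has a minimal free cellular resolution over $k[\Lambda_Q]$ whose cells are indexed by the words of a regular language.
\end{cor}

Part (ii) of Theorem \ref{main-dilate} also shows that a single translate of the nef cone consists of line bundles with quadratic Gr\"obner bases.

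\begin{cor}
Every projective toric variety $X$ of positive dimension carries an ample line bundle $L_0$ with the following property. For every nef line bundle $L$ on $X$, the section ring of $L_0\otimes L$ is generated in degree one and has a quadratic Gr\"obner basis in its torus-invariant coordinates.
\end{cor}

\begin{proof}
The nef classes in the Picard group of $X$ form a finitely generated monoid. Let $P_1,\dots,P_m$ be the lattice polytopes of a set of nontrivial generators, and let $L_0$ be the line bundle of $\sum_i(\dim P_i)P_i$. It is ample, since every generator occurs with a positive coefficient. Up to translation, the polytope of $L_0\otimes L$ is $\sum_ic_iP_i$ with $c_i\ge\dim P_i$.
\end{proof}

Sturmfels \cite{St2} raised the question of whether every smooth projectively normal toric variety has a quadratic Gr\"obner basis. This has recently been verified for smooth reflexive polytopes of dimension at most nine \cite{QT}. The sets $S_i$ in Theorem \ref{main-transversal} may be repeated, so that theorem gives a positive answer, in every dimension, for each nestohedron $\sum_Sy_S\Delta_S$ with positive integer coefficients. These smooth polytopes include the graph associahedra \cite{Po}.

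\section{Some remarks and open questions}\label{questions}

\begin{rk}
Neither bound in Theorem \ref{main-dilate}(i) can be lowered by one for all polytopes. The triangle of Example \ref{triangle} has dimension $2$ and $h^*$-polynomial $1+t+t^2$, and its toric ideal is generated by the cubic $z_pz_qz_r-z_o^3$.
\end{rk}

\begin{rk}
The initial ideals in Theorem \ref{main-dilate} are usually not squarefree; for instance, they contain the square of every fractional variable. The theorem therefore does not settle whether some dilation factor depending only on the dimension always gives a unimodular triangulation (see \cite{HPPS}).
\end{rk}

\begin{qn}
If $d\ge3$, does $(d-1)P$ have a quadratic Gr\"obner basis for every lattice polytope $P$ of dimension $d$? Theorem \ref{main-dilate}(i) answers this when $P$ has no interior lattice point, since then $\deg h_P^*\le d-1$.
\end{qn}

\begin{qn}
Is there a function $\ell(d)$ such that every lattice $d$-polytope whose edges all have lattice length at least $\ell(d)$ has a quadratic Gr\"obner basis?
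\end{qn}

\begin{qn}
Does the toric ideal of every transversal \emph{matroid} have a quadratic Gr\"obner basis? Theorem \ref{main-transversal} does not cover this case. There the elements $f_1,\dots,f_m$ of a basis must be distinct, whereas two colours may have the same parent in a cell, so the anchor need not be a basis.
\end{qn}

\end{document}
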